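\documentclass{amsart}
\usepackage{amsthm,amssymb,enumerate}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\ee}{\mathbf e}
\newcommand{\vv}{\mathbf v}
\newcommand{\ba}{\mathbf a}
\newcommand{\eps}{\epsilon}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Uu}{\mathcal U}
\newcommand{\Ww}{\mathcal W}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\jp}{\langle p\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Translators with prescribed blowdown]{Translators with Prescribed Blowdown for Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if $\Sigma$ is a properly embedded self-shrinker in $\RR^n$ with bounded curvature, then $\Sigma\times\RR$ is the tangent flow at time $-\infty$, with multiplicity one, of a complete translating solution to mean curvature flow in $\RR^{n+1}$. The translators minimize area in Ilmanen's metric, and so are smooth if $n\le 6$. In $\RR^4$, they include nonconvex examples with entropy less than $2$ and stable examples with arbitrarily large first Betti number.
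\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, write points of $\RR^{n+1}$ as $X=(x,z)$ with $x\in\RR^n$, and let $\ee=\partial/\partial z$.
A hypersurface $M\subset\RR^{n+1}$ is called a {\bf translator} if its mean curvature vector is $-\ee^\perp$, so that $M-t\ee$ moves by mean curvature.
Translators are the critical points of $\int_Me^{-z}$, which is area in Ilmanen's {\bf translator metric} $g_{ij}=e^{-2z/n}\delta_{ij}$~\cite{ilmanen}.
A {\bf shrinker} is a hypersurface whose mean curvature vector at each point $p$ is $-p^\perp/2$.

The distant past of a translator is recorded by the hypersurfaces
\[
   M^r=r^{-1}(M+r^2\ee),
\]
the time $-1$ slices of the parabolic rescalings of the flow.
If $M^r$ converges smoothly and with multiplicity one to $S$ as $r\to\infty$, we call $S$ the {\bf blowdown} of $M$.
The rescaled flows then converge to $t\mapsto\sqrt{-t}\,S$, so $S$ is a shrinker.
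Also, $M^r+\zeta\ee=(r'/r)M^{r'}$ with $r'=\sqrt{r^2+\zeta r}$, so $S$ has the form $\Sigma\times\RR$.
Which shrinkers $\Sigma$ occur in this way? Our main result is that all those of bounded curvature do.

\begin{theorem}\label{main-theorem}
Let $\Sigma$ be a smooth, connected, properly embedded shrinker in $\RR^n$ with bounded second fundamental form.
Then there is a connected translator $M\subset\RR^{n+1}$, without boundary, such that:
\begin{enumerate}[\upshape (1)]
\item\label{min-item} $M$ is area-minimizing in the translator metric. It is smooth and properly embedded if $n\le6$. In general, its singular set has Hausdorff dimension at most $n-7$.
\item\label{blowdown-item} The blowdown of $M$ is $\Sigma\times\RR$.
\item\label{entropy-item} $M$ and $\Sigma$ have the same entropy.
\item\label{compact-item} If $\Sigma$ is compact, then for large $T$ the set $M\cap\{z\ge-T\}$ is compact, and $M\cap\{z\le-T\}$ is smooth and diffeomorphic to $\Sigma\times[0,\infty)$.
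\end{enumerate}
Furthermore, there is a family $M_\ba$ of distinct such translators, indexed by the vectors $\ba$ in the unstable space of the Jacobi operator of $\Sigma$.
\end{theorem}

\begin{corollary}\label{iff-corollary}
Suppose $n\le 6$. A connected, properly embedded shrinker in $\RR^{n+1}$ with bounded curvature is the blowdown of a smooth translator if and only if it is invariant under vertical translations.
\end{corollary}

The curvature hypothesis holds for compact shrinkers, for asymptotically conical shrinkers, and for their products with Euclidean spaces.
By L.~Wang's description of ends~\cite{lu-wang}, it also holds for every properly embedded shrinker of finite topology in $\RR^3$.

We do not know whether that hypothesis can be dropped, or whether $M$ can always be taken to be smooth when $n\ge7$.

As far as we know, the only blowdowns known previously were the generalized cylinders $\mathbf S^k\times\RR^{n-k}$ (including hyperplanes).
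They arise from the bowl soliton~\cite{altschuler-wu} and from the convex translators of~\cite{xj-wang} and~\cite{himw}.
That case is now well understood. The bowl is the only translator with blowdown $\mathbf S^{n-1}\times\RR$, up to translation~\cite{hershkovits, chhw}, and Bamler and Lai~\cite{bamler-lai} have classified all ancient flows with cylindrical blowdown.
For the nonconvex examples in $\RR^3$, such as those in~\cite{hmw} and~\cite{ddn}, the limit of $M^r$ has higher multiplicity or is not smooth.
The nonconvex entire graphs of D\'avila, del Pino and Wei~\cite{ddw} are mean convex, and a mean convex shrinker is a generalized cylinder~\cite{huisken, cm}.
For the same reason, if $\Sigma$ is not a generalized cylinder, then the mean curvature of our translators changes sign. Thus they minimize area without being graphs.

Two related realization problems have been solved.
Ancient flows coming out of a compact or asymptotically conical shrinker are constructed in~\cite{choi-mantoulidis, ccms}.
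Chen, Lee, Sun and Zhao~\cite{clsz} show that such shrinkers, and their products with $\RR^k$, are tangent flows of closed embedded flows.
Those constructions solve parabolic problems and do not yield translators.

Our method shares its use of Plateau problems and a flux inequality with the construction of tridents by Hoffman, Mart\'in and White~\cite{hmw}.
They solve Plateau problems in the translator metric, using the fact that vertical translations are homotheties of $g$.
That fact turns the area of a solution into a boundary flux, and so bounds it by the area of the vertical wall standing on the boundary.
They deduce that there is a critical width beyond which the wall itself minimizes. The complete translator appears at the place where minimizers of nearly critical width leave the wall.

We work with the track $\{(\sqrt{-z}\,p,z):p\in\Sigma,\ z<0\}$ of the shrinker. Far down, the track is nearly vertical and as wide as we like.
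Because $\Sigma$ is unstable, we first correct the track to high order.
We then prove that a minimizer whose boundary lies on the corrected track at height $-R$ follows it up to a height independent of $R$. Nothing needs to be known about how the minimizer behaves after it leaves.
Finally, a Gaussian-weighted form of the flux inequality bounds the entropy by that of $\Sigma$, and this forces multiplicity one.

Here is a guide to the remaining sections.
In~\S\ref{flux-section}, we solve the Plateau problems and prove the flux inequality.
In~\S\ref{approx-section}, we correct the track.
In~\S\ref{existence-section}, we construct $M_\ba$, and in~\S\ref{blowdown-section} we identify its blowdown.
In~\S\ref{compact-section}, we specialize to compact shrinkers and describe some examples in $\RR^4$.

\section{Area and Flux}\label{flux-section}

By a {\bf minimizing hypersurface} we mean an $n$-dimensional flat chain mod~$2$ in $\RR^{n+1}$ whose $g$-area cannot be decreased by a compactly supported change that keeps the boundary fixed. We identify the chain with its support.
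Away from its boundary, such a chain is locally the boundary of a set of least weighted perimeter, so the following standard facts apply (see~\cite[Chapter~7]{simon}).
The singular set has dimension at most $n-7$.
A point at which some tangent cone lies in a halfspace is a regular point.
A sequence of minimizing hypersurfaces whose boundaries go to infinity has a subsequence converging to a minimizing hypersurface, both as measures and locally in Hausdorff distance.

All integrals, derivatives and norms below are Euclidean, and matrices carry the operator norm. For a $C^2$ function $f$ with $Df\ne0$, let
\[
   Qf=\Delta f-\frac{D^2f(Df,Df)}{|Df|^2}-\frac{\partial f}{\partial z}.
\]
The first two terms are the trace of $D^2f$ on the hyperplane $(Df)^\perp$. Note that $Q(-f)=-Qf$.

\begin{lemma}\label{max-lemma}
Let $M$ be a minimizing hypersurface.
\begin{enumerate}[\upshape (1)]
\item\label{Q-item} If $f|M$ has a local maximum at $X\notin\partial M$ and if $Df(X)\neq0$, then $Qf(X)\le0$.
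\item\label{z-item} On $M\setminus\partial M$, the function $z$ has no local minimum and the function $|x|^2+z$ has no local maximum.
\item\label{back-item} Suppose that $\partial M\subset\{z\le z'\}$ and that $(x_0,z_0)\in M$ with $z_0>z'$. Then $M$ contains a point $(x',z')$ with $|x'-x_0|^2\le3n(z_0-z')$.
\end{enumerate}
\end{lemma}

\begin{proof}
In~\eqref{Q-item}, the tangent cones at $X$ lie in a halfspace, so $X$ is a regular point. The vector $Df(X)$ is normal to $M$, and hence $Qf=\Delta_Mf\le0$ at $X$.

Assertion~\eqref{z-item} follows because $Q(-z)=1$ and $Q(|x|^2+z)\ge2(n-1)-1>0$.

For~\eqref{back-item}, the function $f=|x-x_0|^2+3nz$ attains its minimum on $M\cap\{z\ge z'\}$. Since $Q(-f)\ge-2n+3n>0$, it does so at a point $(x',z')$. Now use $f(x',z')\le f(x_0,z_0)$.
\end{proof}

\begin{proposition}\label{plateau-proposition}
Let $U\subset\RR^n$ be a bounded open set with piecewise smooth boundary, and let $\Gamma=\partial U\times\{-R\}$.
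There is a compact minimizing hypersurface $M\subset\{z\ge-R\}$ with boundary $\Gamma$, and $M\cap\{z=-R\}=\Gamma$.
Every path in $\{z\ge-R\}$ from $U\times\{-R\}$ to $(\RR^n\setminus\overline U)\times\{-R\}$ meets $M$.
\end{proposition}

\begin{proof}
Let $B$ be a closed ball containing $U$ and let $K=B\times[-R,\infty)$.
By compactness and lower semicontinuity, there is a chain $M$ of least $g$-area among locally finite chains in $K$ with boundary $\Gamma$.
The Euclidean nearest point retraction onto $K$ is $1$-Lipschitz and does not decrease $z$, so it does not increase $g$-area. Thus $M$ is minimizing in $\RR^{n+1}$.

Fix $x_1\notin B$. For $c>0$, let $f=|x-x_1|^2+z-ce^{z/2}$. On $K$ we have $Df\ne0$ and
\[
  Qf\ge2(n-1)-1+(c/2-c/4)e^{z/2}>0,
\]
and $f\to-\infty$ as $z\to\infty$. By Lemma~\ref{max-lemma}, $f|M$ attains its maximum on $\Gamma$. Letting $c\to0$, we see that $M$ is compact.

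By Lemma~\ref{max-lemma}\eqref{z-item}, $M\cap\{z=-R\}=\Gamma$.
The last assertion holds because $M$ and $U\times\{-R\}$ together bound a region in $\{z\ge-R\}$.
\end{proof}

For an $n$-dimensional surface $M$, let
\[
  \rho(Y,s)=(4\pi s)^{-n/2}e^{-|Y|^2/4s},\qquad F_{X_0,s}(M)=\int_M\rho(X-X_0,s)\,d\Hh^n.
\]
The {\bf entropy} $\lambda(M)$ is the supremum of $F_{X_0,s}(M)$ over all $X_0$ and $s>0$.
The same definitions are used in dimension $n-1$. For a properly embedded shrinker, $\lambda(\Sigma)=F_{0,1}(\Sigma)$~\cite{cm, ding-xin}.

\begin{proposition}[Flux Inequality]\label{flux-proposition}
Let $M$ and $\Gamma$ be as in Proposition~\ref{plateau-proposition}. For every smooth vectorfield $\vv$,
\begin{equation}\label{flux}
  \left|\int_M(\Div_M\vv-\vv\cdot\ee^\perp)\,d\Hh^n\right|\le\int_\Gamma|\vv|\,d\Hh^{n-1}.
\end{equation}
Consequently, for every $X_0$ and $s_0>0$,
\begin{equation}\label{gauss-flux}
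  F_{X_0,s_0}(M)\le\int_{s_0}^\infty\int_\Gamma\rho(Y,s)\left(1+\frac{|Y|}{2s}\right)d\Hh^{n-1}\,ds,
\end{equation}
where $Y=X-X_0+(s-s_0)\ee$.
\end{proposition}

For $\vv=e^{-z}\ee$, inequality~\eqref{flux} says that the $g$-area of $M$ is at most that of the wall $\partial U\times[-R,\infty)$. This is the inequality in~\cite[Lemma~2]{hmw}.
Inequality~\eqref{gauss-flux} is a form of Huisken's monotonicity formula~\cite{huisken} with a boundary term; compare~\cite{white-boundary}.

\begin{proof}
Since $M$ is compact, we may assume that $\vv$ has compact support.
Move $M$ for time $t$ by the flow of $e^z\vv$, and attach the strip swept out by $\Gamma$. The result has boundary $\Gamma$, so its $g$-area is at least that of $M$.
The strip has $g$-area at most $|t|\int_\Gamma|\vv|+o(t)$. The first variation of the $g$-area of $M$ is
\[
  \int_Me^{-z}\bigl(\Div_M(e^z\vv)-e^z\vv\cdot\ee\bigr)=\int_M(\Div_M\vv-\vv\cdot\ee^\perp).
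\]
As $t$ can have either sign, \eqref{flux} follows.

Now let $\rho=\rho(Y,s)$ and $\vv=D\rho+\rho\,\ee$. From $\rho_s=\Div_MD\rho+|(D\rho)^\perp|^2/\rho$, we get
\[
  \frac{d}{ds}\rho(Y,s)=\rho_s+D\rho\cdot\ee=\Div_M\vv-\vv\cdot\ee^\perp+\frac{|\vv^\perp|^2}{\rho}.
\]
Thus $(d/ds)\int_M\rho\ge-\int_\Gamma|\vv|$ by~\eqref{flux}.
The integral $\int_M\rho$ equals $F_{X_0,s_0}(M)$ at $s=s_0$ and tends to $0$ as $s\to\infty$.
Since $|\vv|\le\rho\,(1+|Y|/2s)$, integrating in $s$ gives~\eqref{gauss-flux}.
\end{proof}

\section{Correcting the Track}\label{approx-section}

From now on, $\Sigma$ is as in Theorem~\ref{main-theorem}.
Let $\Omega$ be a component of $\RR^n\setminus\Sigma$, the bounded one if $\Sigma$ is compact, and let $\nu$ be its outward unit normal.
Write $A=\nabla\nu$ and $H=\tr A$, so that $H=\frac12p\cdot\nu$. Let $\jp=(1+|p|^2)^{1/2}$.

The flow $\sqrt{-t}\,\Sigma$ has bounded curvature for $-2\le t\le-1$, so every covariant derivative of $A$ is bounded~\cite{ecker-huisken}.
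By~\cite{ding-xin},
\begin{equation}\label{growth}
   \Hh^{n-1}(\Sigma\cap\{|p|\le\varrho\})\le C\varrho^{n-1}\quad\text{for $\varrho\ge1$}.
\end{equation}
By Lemma~\ref{tube-lemma} below, there is an $r_0\in(0,1]$ with $r_0\sup|A|\le\frac12$ such that each point $\xi$ within distance $r_0$ of $\Sigma$ can be written uniquely as
\[
   \xi=p+h\,\nu(p),\qquad p\in\Sigma,\quad|h|\le r_0.
\]
We regard $p$ and $h$ as smooth functions of $\xi$ on this {\bf tube}.

Let $\Pp$ be the space of smooth functions on $\Sigma$ each of whose covariant derivatives grows at most polynomially in $\jp$. The {\bf Jacobi operator} is
\[
  L=\mathcal L+|A|^2+\tfrac12,\qquad\text{where }\mathcal L=\Delta_\Sigma-\tfrac12p\cdot\nabla.
\]
The next lemma is of a familiar kind (compare~\cite{cm, bernstein-wang}). In it, integrals and function spaces are taken with respect to $e^{-|p|^2/4}d\Hh^{n-1}$.

\begin{lemma}\label{linear-lemma}
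The operator $L$ is self-adjoint and bounded above on $L^2$, and has compact resolvent.
If $\alpha\in\RR$, $f\in\Pp$, and $u\in W^{1,2}$ solves $(L-\alpha)u=f$, then $u\in\Pp$.
\end{lemma}

\begin{proof}
Multiply $\mathcal L|p|^2=2(n-1)-|p|^2$ by $\psi^2$ and integrate by parts to get
\begin{equation}\label{poincare}
  \int|p|^2\psi^2\le16\int|\nabla\psi|^2+4(n-1)\int\psi^2.
\end{equation}
Since $\Sigma$ is proper, $W^{1,2}$ therefore embeds compactly in $L^2$. As $|A|$ is bounded, the first assertion follows.

Let $k=\jp^{2j}$. Then $k\in W^{1,2}$ by~\eqref{growth}, and $\mathcal Lk=(-j+o(1))k$ as $|p|\to\infty$.
Fix $j$ so large that $(L-\alpha)k\le-|f|$ on $\{|p|\ge\varrho\}$ for all large $\varrho$.
Given such a $\varrho$, choose $K\ge1$ with $u\le Kk$ on $\{|p|\le\varrho\}$, and let $\psi=(u-Kk)^+$.
Where $\psi>0$, we have $(L-\alpha)\psi\ge0$. Hence $\int|\nabla\psi|^2\le C\int\psi^2$ with $C$ independent of $\varrho$.
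If $\varrho$ is large, \eqref{poincare} forces $\psi=0$. The same applies to $-u$, so $u$ grows polynomially.
Schauder estimates on balls of radius comparable to $1/\jp$ give polynomial bounds for its derivatives.
\end{proof}

The {\bf unstable space} $\Uu\subset\Pp$ is the span of the solutions of $L\phi=\mu\phi$ in $W^{1,2}$ with $\mu>0$. It is finite-dimensional.
We write $\mu_1$ for the largest eigenvalue, and $\ba_\mu$ for the component of $\ba\in\Uu$ in the kernel of $L-\mu$.

On $\{z<0\}$, we use the variables
\[
   \eps=\frac1{|z|},\qquad\tau=\log\eps,\qquad\xi=\sqrt\eps\,x.
\]
Thus $\tau\to-\infty$ as $z\to-\infty$. Let $Z=\partial_\tau+\frac12\xi\cdot D_\xi$. If $\Phi(x,z)=\Psi(\xi,\tau)$, then
\begin{equation}\label{chain}
\begin{gathered}
  D_x\Phi=\sqrt\eps\,D_\xi\Psi,\qquad\Phi_z=\eps Z\Psi,\\
  D_x^2\Phi=\eps D_\xi^2\Psi,\qquad D_x\Phi_z=\eps^{3/2}D_\xi Z\Psi,\qquad\Phi_{zz}=\eps^2(Z^2+Z)\Psi.
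\end{gathered}
\end{equation}

Given a function $v(p,\tau)$, define $\Phi_v$ at points with $\xi$ in the tube by
\[
   \Phi_v(x,z)=\Psi(\xi,\tau)=h-v(p,\tau).
\]
Let $Jv=(v,\nabla v,\nabla^2v,v_\tau,\nabla v_\tau,v_{\tau\tau})$. By~\eqref{chain},
\[
   Q\Phi_v=\eps\,G(p,h,\eps,Jv),
\]
where $G(p,h,\eps,J)$ is rational in $(h,\eps,J)$, with coefficients built from $p^\top$, $A$ and $\nabla A$.
Its denominators are powers of $\det(I+hA)$ and of $|D_\xi\Psi|^2+\eps(Z\Psi)^2\ge1$.
Hence, in the range $|h|\le r_0$, $0\le\eps\le1$, $|J|\le1$, each derivative of $G$ is bounded by a constant times a power of $\jp$.

For $\eps=0$, $G$ is the trace of $D^2_\xi\Psi$ on $(D_\xi\Psi)^\perp$ minus $Z\Psi$. In particular, if $\kappa_i$ are the eigenvalues of $A$, then
\begin{equation}\label{G-zero}
   G(p,h,0,0)=\sum_i\frac{\kappa_i}{1+h\kappa_i}-H-\frac h2.
\end{equation}
This vanishes at $h=0$, and its $h$-derivative is bounded independently of $p$.
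The linearization of $G$ in $J$ at $(h,\eps,J)=0$ is $v_\tau-\mathcal Lv$.
The zero set of $\Phi_v$ is given by $h=v$, and on it
\begin{equation}\label{E-equation}
   \mathcal E[v]:=G(p,v,e^\tau,Jv)=v_\tau-Lv+N(p,e^\tau,Jv),
\end{equation}
where $N(p,\eps,J)$ and its first derivatives in $J$ vanish at $(\eps,J)=(0,0)$.

\begin{theorem}\label{approx-theorem}
There is a constant $C_0$, depending only on $\Sigma$, with the following property.
For each $\beta>\mu_1$ and $\ba\in\Uu$, there are a smooth function $V=V_\ba(p,\tau)$ and numbers $\kappa\in(0,\frac14)$ and $T\ge1$ such that, at all points of
\[
    \Ww=\{z\le-T,\ |\xi|\le|z|^\kappa\}
\]
with $\xi$ in the tube, $\Phi=\Phi_V$ satisfies
\begin{gather}
  |V|<r_0/4,\qquad|\nabla V|\le1/2,\label{V-small}\\
  \sqrt\eps\le|D_x\Phi|\le2\sqrt\eps,\qquad|\Phi_z|\le C_0\eps,\qquad|D^2\Phi|\le C_0\eps,\label{Phi-bounds}\\
  |Q\Phi|\le\eps\,(C_0|\Phi|+\eps^\beta).\label{Q-bound}
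\end{gather}
As $\tau\to-\infty$, $V$ tends to $0$ smoothly on compact subsets of $\Sigma$.
If $\ba\ne\ba'$ and $\mu$ is the least eigenvalue with $\ba_\mu\ne\ba'_\mu$, then on compact subsets of $\Sigma$,
\begin{equation}\label{difference}
   V_\ba-V_{\ba'}=e^{\mu\tau}(\ba_\mu-\ba_\mu')+o(e^{\mu\tau}).
\end{equation}
\end{theorem}

\begin{proof}
Let $\mathcal S\subset(0,\infty)$ be the additive semigroup generated by $1$ and the positive eigenvalues of $L$. It has only finitely many elements in each bounded interval.
We first solve $\mathcal E[v]=0$ by a formal series
\[
   v=\sum_{\alpha\in\mathcal S}e^{\alpha\tau}v_\alpha,
\]
where each $v_\alpha$ is a polynomial in $\tau$ with coefficients in $\Pp$.
Substitute the series into~\eqref{E-equation}, with $N$ replaced by its Taylor series in $(\eps,J)$. The coefficient of $e^{\alpha\tau}$ gives
\[
    (\partial_\tau+\alpha-L)v_\alpha=f_\alpha.
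\]
Here $f_\alpha$ is a polynomial in $\tau$ with coefficients in $\Pp$. Since $N$ has no term linear in $J$ alone, $f_\alpha$ involves only the $v_{\alpha'}$ with $\alpha'<\alpha$.
Write $f_\alpha=f^0+f^1$, with $f^0$ in the kernel of $L-\alpha$ and $f^1$ orthogonal to it. Then
\[
  v_\alpha=\ba_\alpha+\int_0^\tau f^0\,d\tau+\sum_{i\ge0}(-\partial_\tau)^i(\alpha-L)^{-i-1}f^1
\]
is a solution. The sum is finite, and the coefficients lie in $\Pp$ by Lemma~\ref{linear-lemma}. This defines the $v_\alpha$ recursively.

Let $V$ be the sum of the terms with $\alpha\le\beta+1$. The last two assertions of the theorem are immediate from the recursion.

Let $\gamma$ be the least element of $\mathcal S$. There are $C$ and $q\ge1$ such that, for $\tau\le0$,
\[
   |JV|\le C\jp^q\eps^{\gamma/2},
\]
and such that, by Taylor's theorem,
\[
   |\mathcal E[V]|\le C\jp^q\eps^{\beta+1}\quad\text{wherever $|JV|\le r_0$}.
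\]
(The uncancelled terms have exponents strictly greater than $\beta+1$, which absorbs the powers of $\tau$.) Increasing $C$ and $q$, we may also assume that
\[
  |G_h(p,h,\eps,J)-G_h(p,h,0,0)|\le C\jp^q(\eps+|J|).
\]
Now choose $\kappa$ small and then $T$ large, so that whenever $\eps\le1/T$ and $|p|\le2\eps^{-\kappa}$,
\[
   C\jp^q(\eps+|JV|)\le r_0/8,\qquad\sqrt\eps\,\jp\le1.
\]
We may take $C\ge1$, so~\eqref{V-small} holds. Also $|\mathcal E[V]|\le\eps^\beta$.

With constants depending only on $\Sigma$, we have
\begin{gather*}
  |D_\xi\Psi|^2=1+|(I+hA)^{-1}\nabla V|^2,\qquad Z\Psi=H+h/2+O(\jp|JV|),\\
  D^2_\xi\Psi=O(1),\qquad D_\xi Z\Psi=O(\jp),\qquad Z^2\Psi=O(\jp^2).
\end{gather*}
Together with~\eqref{chain}, these give~\eqref{Phi-bounds}.

Finally, fix $(p,\tau)$ and consider $h\mapsto G(p,h,\eps,JV)$. Its value at $h=V$ is $\mathcal E[V]$. By~\eqref{G-zero} and the choice of $\kappa$ and $T$, its derivative is bounded by a constant depending only on $\Sigma$. Since $h-V=\Phi$, we get~\eqref{Q-bound}.
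\end{proof}

It remains to justify the existence of the tube.

\begin{lemma}\label{tube-lemma}
The map $(p,h)\mapsto p+h\nu(p)$ is injective on $\Sigma\times[-r_0,r_0]$ for some $r_0>0$.
\end{lemma}

\begin{proof}
Since $|A|$ is bounded, intrinsic balls of a fixed small radius are graphs with bounded second derivatives, and the map is injective over each of them for small $|h|$.
If two such balls are disjoint and have nearby centers, then they are nearly parallel at the centers. Thus it suffices to show that
\[
   w(p)=\inf\{|h|:h\ne0,\ p+h\nu(p)\in\Sigma\}
\]
has a positive lower bound. As $\Sigma$ is properly embedded, $w$ is lower semicontinuous and locally bounded away from $0$.

Suppose that $\inf w=0$. For $\theta>0$, let $p_\theta$ minimize $w+\theta|p|^2$. As $\theta\to0$, we have $w(p_\theta)\to0$ and therefore $|p_\theta|\to\infty$.
For small $\theta$, a second sheet of $\Sigma$ is the normal graph of a function $f$ near $p_\theta$, with $|f(p_\theta)|=w(p_\theta)$ and with $f$ and $\nabla f$ small. Reversing $\nu$ if necessary, we assume that $f>0$.
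Since $w\le f$, the function $f+\theta|p|^2$ has a local minimum at $p_\theta$.
The Hessian of $|p|^2$ on $\Sigma$ is $2I-4HA$, so at $p_\theta$,
\[
    \nabla f=-2\theta p^\top,\qquad\nabla^2f\ge-C\theta I.
\]

Define $p$ and $h$ locally using the first sheet, and let $\Psi=h-f(p)$. Let $P$ be the tangent plane to the second sheet. The shrinker equation for that sheet is
\[
   \tr_PD^2\Psi=\tfrac12\xi\cdot D\Psi=H+\tfrac12f-\tfrac12p^\top\cdot(I+fA)^{-1}\nabla f.
\]
At $p_\theta$, the right side is at least $H+\frac12\theta|p^\top|^2$. The left side is at most
\[
   \sum_i\frac{\kappa_i}{1+f\kappa_i}+C\theta+C|\nabla f|\le H+C\theta(1+|p|).
\]
Since $|p^\top|^2=|p|^2-4H^2$, it follows that $|p_\theta|$ is bounded, a contradiction.
\end{proof}

\section{Existence}\label{existence-section}

We begin by fixing three constants that depend only on $\Sigma$. Let $\delta=r_0/4$. Choose $\eta>0$ so that
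\begin{equation}\label{eta}
    C_0\eta+2\sqrt{3n\eta}\le\delta/2,
\end{equation}
and then choose $\beta>\mu_1$ so that
\begin{equation}\label{beta}
    \beta>9C_0+8n+1,\qquad(1+\eta)^\beta>2e.
\end{equation}

Let $\ba\in\Uu$, and let $V$, $\Phi$, $\kappa$ and $\Ww$ be given by Theorem~\ref{approx-theorem}. Define $d$ on $\Ww$ by
\[
   d=\begin{cases}\min\{|\Phi|,\delta\}&\text{if $\xi$ is in the tube},\\ \delta&\text{otherwise}.\end{cases}
\]
By~\eqref{V-small}, $d=\delta$ where $|h|\ge2\delta$. Thus $d$ is locally Lipschitz, and by~\eqref{Phi-bounds},
\begin{equation}\label{d-bounds}
    |D_xd|\le2\sqrt\eps,\qquad|d_z|\le C_0\eps.
\end{equation}

Fix $m\ge\beta/\kappa$. For a large $\Lambda\ge1$, define $b$ on $\{z<0\}$ by
\[
    b=\Lambda\,\eps^\beta\left(1+\frac{|\xi|^2}{m^2}\right)^m.
\]
Direct calculation gives
\begin{equation}\label{b-bounds}
   |D_x\log b|\le\sqrt\eps,\qquad\beta\eps\le(\log b)_z\le(\beta+m)\eps,
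\end{equation}
as well as $|D_x^2\log b|\le2\eps$. The other second derivatives of $\log b$ are $O(\eps^{3/2})$.
Where $b\le1$, we have $\eps^\beta\le1/\Lambda$ and $|\xi|\le m\eps^{-\kappa/2}$.
Hence we can fix $\Lambda$ so large that
\begin{equation}\label{b-region}
   \{b\le1\}\subset\Ww\cap\{|\xi|\le\tfrac12|z|^\kappa\}
\end{equation}
and so that
\begin{equation}\label{b-second}
   |Db|\le2\sqrt\eps\,b,\qquad|D^2b|\le8\eps b\qquad\text{on $\{b\le1\}$}.
\end{equation}

\begin{lemma}\label{barrier-lemma}
Let $\sigma\ge1$. At a point where $\xi$ is in the tube and $\Phi=\sigma b\le\delta$, we have $D(\Phi-\sigma b)\ne0$ and $Q(\Phi-\sigma b)>0$.
The same is true with $-\Phi$ in place of $\Phi$.
\end{lemma}

\begin{proof}
Let $c=\sigma b$, so that $\eps^\beta\le c\le\frac14$. By~\eqref{Phi-bounds} and~\eqref{b-second}, $|Dc|\le2c\,|D\Phi|$.
Thus $D(\Phi-c)\ne0$, and its direction differs from that of $D\Phi$ by at most $4c$.
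The traces of $D^2\Phi$ on the two corresponding hyperplanes therefore differ by at most $8C_0\eps c$. The trace of $D^2c$ on any hyperplane is at most $8n\eps c$.
By~\eqref{Q-bound}, \eqref{b-bounds} and~\eqref{beta},
\[
   Q(\Phi-c)\ge Q\Phi+c_z-(8C_0+8n)\eps c\ge(\beta-9C_0-8n-1)\,\eps c>0.
\]
The estimates used are unchanged if $\Phi$ is replaced by $-\Phi$.
\end{proof}

Now we choose the boundaries. For large $R$, the graph $\{h=V(p,-\log R)\}$ divides the ball $\{|\xi|\le R^\kappa\}$ into two regions. One of them agrees with $\Omega$ outside the tube.
Let $\Omega_R$ be the intersection of that region with $\{|\xi|<\varrho_R\}$, where $\varrho_R\in(\frac12R^\kappa,R^\kappa)$ is chosen so that the sphere $\{|\xi|=\varrho_R\}$ is transverse to the graph.
Let $M_R$ be given by Proposition~\ref{plateau-proposition} for $U=\sqrt R\,\Omega_R$, and let $\Gamma_R$ be its boundary. By~\eqref{b-region},
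\begin{equation}\label{boundary-good}
     d=0\quad\text{on $\Gamma_R\cap\{b\le1\}$}.
\end{equation}

\begin{theorem}[Trapping Theorem]\label{trapping-theorem}
For all large $R$, we have $d\le b$ on $M_R\cap\{b\le\delta\}$.
\end{theorem}

\begin{proof}
Suppose that the maximum $\sigma$ of $d/b$ on that compact set is greater than $1$, and let $X=(x,z)$ be a point where it is attained.
Then $b(X)<\delta$ and $d(X)>0$. By~\eqref{boundary-good}, $X\notin\Gamma_R$, so $z>-R$.

If $d(X)<\delta$, then one of the functions $\pm\Phi-\sigma b$ vanishes at $X$ and has a local maximum on $M_R$ there. This is impossible by Lemmas~\ref{max-lemma}\eqref{Q-item} and~\ref{barrier-lemma}.

Thus $d(X)=\delta$. Let $z'=\max\{(1+\eta)z,-R\}$. By Lemma~\ref{max-lemma}\eqref{back-item}, there is a point $X'=(x',z')\in M_R$ with
\[
    |x'-x|^2\le3n\eta|z|\le3n\eta|z'|.
\]
Join $X$ to $X'$ by moving straight down and then horizontally.
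By~\eqref{b-bounds}, $b$ decreases on the first segment, and $\log b$ increases by at most $\sqrt{3n\eta}\le1$ on the second. More precisely,
\begin{equation}\label{b-drop}
     b(X')\le e\,(z/z')^\beta\,b(X).
\end{equation}
Since $e\delta<1$, the path lies in $\{b\le1\}$ and hence in $\Ww$. By~\eqref{d-bounds} and~\eqref{eta},
\[
     d(X')\ge\delta/2.
\]
By~\eqref{boundary-good}, $X'\notin\Gamma_R$. Hence $z'>-R$, which means that $z'=(1+\eta)z$.
Now~\eqref{b-drop} and~\eqref{beta} give $b(X')<b(X)/2$. Thus $d(X')/b(X')>\sigma$, contrary to the definition of $\sigma$.
\end{proof}

For $p\in\Sigma$ and $z<0$, consider the normal segment
\[
    I(p,z)=\{(\sqrt{-z}\,(p+h\nu(p)),z):|h|\le2\delta\}.
\]

\begin{corollary}\label{crossing-corollary}
If $I(p,z)\subset\{b<\delta\}$, then $I(p,z)$ meets $M_R$ for all large $R$.
\end{corollary}

\begin{proof}
Join each endpoint to the plane $\{z=-R\}$ by the curve on which $\xi$ is constant.
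Along these curves, $b<\delta$ and $d=\delta$, so they miss $M_R$ by Theorem~\ref{trapping-theorem}.
One curve ends in $U\times\{-R\}$ and the other ends outside $\overline U\times\{-R\}$. The claim follows from the last assertion of Proposition~\ref{plateau-proposition}.
\end{proof}

\begin{proposition}\label{entropy-proposition}
For each $X_0=(x_0,z_0)$ and $s_0>0$,
\[
     \limsup_{R\to\infty}F_{X_0,s_0}(M_R)\le\lambda(\Sigma).
\]
\end{proposition}

\begin{proof}
We estimate the right side of~\eqref{gauss-flux}. Let $R'=R+z_0+s_0$. On $\Gamma_R$, we have $Y=(x-x_0,s-R')$ and
\[
   \rho(Y,s)=k(s)\,\frac{e^{-|x-x_0|^2/4s}}{(4\pi s)^{(n-1)/2}},\qquad\text{where }k(s)=\frac{e^{-(s-R')^2/4s}}{(4\pi s)^{1/2}}.
\]
Let $I_R=\{s:|s-R'|\le R^{2/3}\}$.
The integral of $k$ over $[s_0,\infty)\setminus I_R$ decays faster than any power of $R$, whereas the area of $\Gamma_R$ and the factor $1+|Y|/2s$ are bounded by powers of $R$.
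So that range of $s$ contributes $o(1)$.

On $I_R$, we have $\int_{I_R}k\,ds\to1$, and $s/R\to1$ uniformly. Substitute $x=\sqrt R\,\xi$.
The integral over $\Gamma_R$ becomes $k(s)$ times
\[
   \int_{\partial\Omega_R}\frac{e^{-R|\xi-x_0/\sqrt R|^2/4s}}{(4\pi s/R)^{(n-1)/2}}\left(1+O\bigl(R^{-1/3}(1+|\xi|)\bigr)\right)d\Hh^{n-1}.
\]
The hypersurfaces $\partial\Omega_R$ converge to $\Sigma$ smoothly on compact sets.
By~\eqref{V-small}, they satisfy~\eqref{growth} with a constant independent of $R$. (The spherical part has area at most $C\varrho_R^{n-1}$ and lies at radius $\varrho_R$.)
Hence the last integral tends to $F_{0,1}(\Sigma)=\lambda(\Sigma)$, uniformly for $s\in I_R$.
\end{proof}

\begin{theorem}[Existence Theorem]\label{existence-theorem}
For each $\ba\in\Uu$, there is a minimizing hypersurface $M=M_\ba$ without boundary such that:
\begin{enumerate}[\upshape (i)]
\item\label{trap-item} $d\le b$ on $M\cap\{b<\delta\}$.
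\item\label{cross-item} $M$ meets every segment $I(p,z)$ that lies in $\{b<\delta\}$.
\item\label{bound-item} $\lambda(M)\le\lambda(\Sigma)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $M$ be a subsequential limit of $M_R$ as $R\to\infty$.
Properties~\eqref{trap-item} and~\eqref{cross-item} follow from Theorem~\ref{trapping-theorem}, Corollary~\ref{crossing-corollary}, and Hausdorff convergence.
Property~\eqref{bound-item} follows from Proposition~\ref{entropy-proposition} and convergence as measures.
\end{proof}

In particular, $M$ is nonempty, and Assertion~\eqref{min-item} of Theorem~\ref{main-theorem} holds.

\section{Behavior as $z\to-\infty$}\label{blowdown-section}

\begin{theorem}\label{blowdown-theorem}
The hypersurface $M=M_\ba$ has blowdown $\Sigma\times\RR$. It is connected, and $\lambda(M)=\lambda(\Sigma)$.
If $\ba\ne\ba'$, then $M_\ba\ne M_{\ba'}$.
\end{theorem}

\begin{proof}
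A point $(y,\zeta)\in M^r$ corresponds to the point of $M$ with
\[
    z=r\zeta-r^2,\qquad\xi=y/\sqrt{1-\zeta/r}.
\]
For $(y,\zeta)$ in a fixed compact set, $b$ and $V$ tend to $0$ uniformly as $r\to\infty$.
By Theorem~\ref{existence-theorem}\eqref{trap-item}, the distance from such points of $M^r$ to $\Sigma\times\RR$ tends to $0$.

Let $K\subset\Sigma\times\RR$ be compact, and consider the map $\Pi_r(y,\zeta)=(p(\xi),\zeta)$.
By Theorem~\ref{existence-theorem}\eqref{cross-item}, for large $r$ each point of $K$ is the image of a point of $M^r$ within distance $o(1)$ of it. At such points, $|D\Pi_r|\le1+o(1)$.
By the area formula, every weak limit $\omega$ of the area measures of the $M^r$ satisfies $\omega(K)\ge\Hh^n(K)$. So $\omega$ is at least the area measure of $\Sigma\times\RR$.
On the other hand, by Theorem~\ref{existence-theorem}\eqref{bound-item},
\[
   \int\rho(X,1)\,d\omega\le\lambda(M)\le\lambda(\Sigma)=F_{0,1}(\Sigma\times\RR).
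\]
Hence $\omega$ is exactly the area measure of $\Sigma\times\RR$, and $\lambda(M)=\lambda(\Sigma)$.

It follows that the integral Brakke flows
\[
    t\mapsto r^{-1}(M-r^2t\,\ee)=\sqrt{-t}\,M^{r\sqrt{-t}}\qquad(t<0)
\]
converge to the smooth multiplicity one flow $\sqrt{-t}\,\Sigma\times\RR$. By Brakke's regularity theorem~\cite{brakke, kasai-tonegawa}, the convergence is smooth on compact sets. Thus $\Sigma\times\RR$ is the blowdown of $M$.

Suppose that $M$ were the union of two disjoint, nonempty closed sets. Each would be a minimizing hypersurface.
By Lemma~\ref{max-lemma}\eqref{back-item}, each would contain, for all large $r$, a point $(x,-r^2)$ with $|x|\le2\sqrt n\,r$.
But $\Sigma$ is connected and $M^r$ converges smoothly with multiplicity one, so all such points of $M$ lie in one connected piece of $M$. Therefore $M$ is connected.

Finally, by Theorem~\ref{existence-theorem}, $M_\ba$ meets $I(p,z)$ when $p$ is fixed and $z\to-\infty$, and it does so only at points where
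\begin{equation}\label{expansion}
     h=V_\ba(p,\tau)+O(e^{\beta\tau}).
\end{equation}
Since $\beta>\mu_1$, it follows from~\eqref{difference} that $M_\ba\ne M_{\ba'}$ for $\ba\ne\ba'$.
\end{proof}

This proves all of Theorem~\ref{main-theorem} except Assertion~\eqref{compact-item}, and it proves Corollary~\ref{iff-corollary}.

\section{Compact Shrinkers}\label{compact-section}

In this section, $\Sigma$ is compact.

\begin{proof}[Proof of Assertion~\eqref{compact-item} of Theorem~\ref{main-theorem}]
Let $K=1+\max_\Sigma|p|$. Choose $T'$ so that $b<\delta$ on $\{z\le-T',\ |\xi|\le K\}$.
Where $|\xi|=K$, we have $d=\delta$. So by Theorem~\ref{trapping-theorem}, $M_R$ misses $\{z\le-T',\ |\xi|=K\}$.
Since $\Omega$ is bounded, $\Gamma_R\subset\{|\xi|<K\}$ for large $R$.

If the compact set $M_R\cap\{z\le-T',\ |\xi|\ge K\}$ were nonempty, its lowest point would be a local minimum of $z$ on $M_R\setminus\Gamma_R$. That is ruled out by Lemma~\ref{max-lemma}\eqref{z-item}. Thus
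\[
    M_R\cap\{z\le-T'\}\subset\{|\xi|\le K\}.
\]
By the same lemma, the maximum of $|x|^2+z$ on $M_R\cap\{z\ge-T'\}$ is attained at height $-T'$. Hence it is at most $K^2T'$.

Both bounds pass to the limit $M$. They imply that $M\cap\{z\ge-T\}$ is compact for every $T$.
Together with Theorem~\ref{blowdown-theorem}, they also imply that for large $r$, $M$ is smooth near the plane $\{z=-r^2\}$ and meets it transversely in a normal graph over $r\Sigma$. The assertion follows.
\end{proof}

The uniqueness of the bowl soliton turns out to be special to the round sphere.

\begin{theorem}\label{nonunique-theorem}
Suppose that $\Sigma$ is compact and is not a round sphere. Let $\phi$ be an eigenfunction of $L$ with eigenvalue $\mu_1$.
Then no two of the translators $M_{t\phi}$, $t\in\RR$, are translates of each other.
\end{theorem}

\begin{proof}
We have $LH=H$, and $H$ changes sign~\cite{huisken, cm}. Thus $\mu_1>1$.
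In the proof of Theorem~\ref{approx-theorem} with $\ba=t\phi$, the terms with $\alpha<1$ vanish. So $V_{t\phi}$ and its derivatives are $O(|\tau|\eps)$.
By~\eqref{difference}, $V_{t\phi}-V_{t'\phi}=o(\eps)$.

Suppose that $M_{t\phi}+X_0=M_{t'\phi}$, where $X_0=(x_0,z_0)$. Let $\Phi$ be the function associated with $V_{t\phi}$.
Fix $p\in\Sigma$, and let $X\in M_{t\phi}\cap I(p,z)$. Applying~\eqref{expansion} to both translators (it is uniform in $p$, as $\Sigma$ is compact), we get
\[
     \Phi(X+X_0)-\Phi(X)=o(\eps)\qquad\text{as $z\to-\infty$}.
\]
By~\eqref{chain}, the left side is $\sqrt\eps\,x_0\cdot\nu(p)+o(\sqrt\eps)$. Hence $x_0\cdot\nu\equiv0$, so $x_0=0$.
The left side is then $\eps z_0H(p)+o(\eps)$, so $z_0=0$. Thus $t=t'$ by Theorem~\ref{blowdown-theorem}.
\end{proof}

A complete stable translator in $\RR^3$ has genus zero~\cite{kunikawa-saito}. In $\RR^4$, even minimizing area puts no bound on the topology.

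\begin{corollary}\label{examples-corollary}
In $\RR^4$ there are smooth, properly embedded, one-ended translators that minimize area in the translator metric and have arbitrarily large first Betti number.
There is also such a translator whose end is diffeomorphic to $\mathbf T^2\times[0,\infty)$, whose mean curvature changes sign, and whose entropy is less than $2$.
\end{corollary}

\begin{proof}
If $\Sigma\subset\RR^3$ is compact and has genus $k$, then $M$ is diffeomorphic to the interior of a compact orientable $3$-manifold with boundary $\Sigma$. By Poincar\'e--Lefschetz duality, its first Betti number is at least $k$.
Kapouleas and McGrath~\cite{kapouleas-mcgrath} construct compact embedded shrinkers of arbitrarily large genus.

For the second assertion, recall that there are embedded shrinking tori~\cite{angenent}, and that the one constructed by Drugan and Nguyen~\cite{drugan-nguyen} has entropy less than $2$. Its mean curvature changes sign. Now apply Theorem~\ref{main-theorem}.
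\end{proof}

\begin{thebibliography}{CHHW22}

\bibitem[AW94]{altschuler-wu} S.~J. Altschuler and L.~F. Wu, \emph{Translating surfaces of the non-parametric mean curvature flow with prescribed contact angle}, Calc. Var. Partial Differential Equations \textbf{2} (1994), 101--111.

\bibitem[Ang92]{angenent} S.~B. Angenent, \emph{Shrinking doughnuts}, Nonlinear diffusion equations and their equilibrium states, 3, Birkh\"auser, 1992, 21--38.

\bibitem[BL25]{bamler-lai} R.~H. Bamler and Y.~Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

\bibitem[BW17]{bernstein-wang} J.~Bernstein and L.~Wang, \emph{A topological property of asymptotically conical self-shrinkers of small entropy}, Duke Math. J. \textbf{166} (2017), 403--435.

\bibitem[Bra78]{brakke} K.~A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.

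\bibitem[CLSZ26]{clsz} J.~Chen, T.-K. Lee, A.~Sun, and X.~Zhao, \emph{Closed mean curvature flows with prescribed tangent flows}, arXiv:2607.23879.

\bibitem[CCMS24]{ccms} O.~Chodosh, K.~Choi, C.~Mantoulidis, and F.~Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math. \textbf{237} (2024), 121--220.

\bibitem[CHHW22]{chhw} K.~Choi, R.~Haslhofer, O.~Hershkovits, and B.~White, \emph{Ancient asymptotically cylindrical flows and applications}, Invent. Math. \textbf{229} (2022), 139--241.

\bibitem[ChM22]{choi-mantoulidis} K.~Choi and C.~Mantoulidis, \emph{Ancient gradient flows of elliptic functionals and Morse index}, Amer. J. Math. \textbf{144} (2022), 541--573.

\bibitem[CM12]{cm} T.~H. Colding and W.~P. Minicozzi II, \emph{Generic mean curvature flow I: generic singularities}, Ann. of Math. \textbf{175} (2012), 755--833.

\bibitem[DdPN17]{ddn} J.~D\'avila, M.~del Pino, and X.~H. Nguyen, \emph{Finite topology self-translating surfaces for the mean curvature flow in $\mathbb R^3$}, Adv. Math. \textbf{320} (2017), 674--729.

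\bibitem[DdPW26]{ddw} J.~D\'avila, M.~del Pino, and J.~Wei, \emph{A Bernstein problem for translating solutions to the mean curvature flow}, arXiv:2609.04675.

\bibitem[DX13]{ding-xin} Q.~Ding and Y.~L. Xin, \emph{Volume growth, eigenvalue and compactness for self-shrinkers}, Asian J. Math. \textbf{17} (2013), 443--456.

\bibitem[DN18]{drugan-nguyen} G.~Drugan and X.~H. Nguyen, \emph{Shrinking doughnuts via variational methods}, J. Geom. Anal. \textbf{28} (2018), 3725--3746.

\bibitem[EH91]{ecker-huisken} K.~Ecker and G.~Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. \textbf{105} (1991), 547--569.

\bibitem[Her20]{hershkovits} O.~Hershkovits, \emph{Translators asymptotic to cylinders}, J. Reine Angew. Math. \textbf{766} (2020), 61--71.

\bibitem[HIMW19]{himw} D.~Hoffman, T.~Ilmanen, F.~Mart\'in, and B.~White, \emph{Graphical translators for mean curvature flow}, Calc. Var. Partial Differential Equations \textbf{58} (2019), Paper No.~117.

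\bibitem[HMW22]{hmw} D.~Hoffman, F.~Mart\'in, and B.~White, \emph{Nguyen's tridents and the classification of semigraphical translators for mean curvature flow}, J. Reine Angew. Math. \textbf{786} (2022), 79--105; arXiv:1909.09241.

\bibitem[Hui90]{huisken} G.~Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. \textbf{31} (1990), 285--299.

\bibitem[Ilm94]{ilmanen} T.~Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. \textbf{108} (1994), no.~520.

\bibitem[KM23]{kapouleas-mcgrath} N.~Kapouleas and P.~McGrath, \emph{Generalizing the linearized doubling approach, I: General theory and new minimal surfaces and self-shrinkers}, Camb. J. Math. \textbf{11} (2023), 299--439.

\bibitem[KT14]{kasai-tonegawa} K.~Kasai and Y.~Tonegawa, \emph{A general regularity theory for weak mean curvature flow}, Calc. Var. Partial Differential Equations \textbf{50} (2014), 1--68.

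\bibitem[KS19]{kunikawa-saito} K.~Kunikawa and S.~Saito, \emph{Remarks on topology of stable translating solitons}, Geom. Dedicata \textbf{202} (2019), 1--8.

\bibitem[Sim83]{simon} L.~Simon, \emph{Lectures on geometric measure theory}, Proc. Centre Math. Anal. Austral. Nat. Univ. \textbf{3}, 1983.

\bibitem[LW16]{lu-wang} L.~Wang, \emph{Asymptotic structure of self-shrinkers}, arXiv:1610.04904.

\bibitem[XW11]{xj-wang} X.-J. Wang, \emph{Convex solutions to the mean curvature flow}, Ann. of Math. \textbf{173} (2011), 1185--1239.

\bibitem[Whi21]{white-boundary} B.~White, \emph{Mean curvature flow with boundary}, Ars Inven. Anal. (2021), Paper No.~4.

\end{thebibliography}

\end{document}
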